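\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rico}{\mathring{\operatorname{Ric}}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}

\begin{document}

\title{Almost Einstein metrics on connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many closed four-manifolds carry no Einstein metric, nor any metric
whose Ricci curvature is nearly constant and negative. We show that
every closed four-manifold acquires a metric with Ricci curvature as
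close to $-3$ as we wish after connected sum with enough copies of
$S^2\times S^2$. In each dimension $n\geq 4$, every closed manifold is
a connected summand of one that is almost Einstein in the same sense.
This is false for $n=3$.
\end{abstract}

\maketitle

\section{Introduction}

A metric in dimension $n\geq3$ is Einstein when its traceless Ricci
tensor $\Rico$ vanishes. This has analytic consequences, such as
Schur's lemma, and in low dimensions it has topological ones as well
\cite{Besse}. De Lellis and Topping \cite{DT} proved that Schur's lemma
is stable in $L^2$ when $\Ric\geq0$. They also observed that for
$n\geq5$ a small $L^2$ norm of $\Rico$ does not prevent a manifold from
being a connected sum, because thin necks are cheap. A thin neck is no
longer cheap if $n=4$, or if we measure $\Rico$ pointwise.

Here we study how much topology is compatible with pointwise smallness.
We set
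$$E(g):=\Ric_g+(n-1)g$$
and call $g$ \emph{$\eps$-Einstein} if $\sup|E(g)|_g<\eps$. Both
$\Rico$ and $R+n(n-1)$ are then uniformly small. All manifolds are
smooth, and the manifold $M$ below is connected but need not be
orientable.

\begin{theorem}\label{t:four}
For any closed $4$-manifold $M$ and any $\eps>0$ there is $k_0$ such
that
$$M\,\#\,k\,(S^2\times S^2)$$
carries an $\eps$-Einstein metric for every $k\geq k_0$.
\end{theorem}

Thus the stable diffeomorphism type, which includes the fundamental
group, the signature and the simplicial volume, is no obstruction at
all. Half of the proof works in every dimension $n\geq4$. It says that
arbitrary topology can be hidden inside a large hyperbolic ball.

\begin{theorem}\label{t:local}
For any closed manifold $M$ of dimension $n\geq4$ and any $\eps>0$
there are a closed simply connected manifold $J$ and a radius $\varrho$
with the following property. If $(N,g)$ is an $\eps$-Einstein
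$n$-manifold containing an isometric copy of a ball of radius $\varrho$
in $\HH^n$, then $M\#J\#N$ carries an $\eps$-Einstein metric which
equals $g$ outside that ball.

For $n=4$ we can take $J$ to be a connected sum of copies of
$S^2\times S^2$. If $M$ has a handle decomposition without
$(n-1)$-handles, for instance if $M$ is simply connected and $n\geq5$,
we can take $J=S^n$.
\end{theorem}

By residual finiteness, every closed hyperbolic manifold has finite
covers containing arbitrarily large balls. This gives the first of the
following statements, and the second is proved in Section
\ref{s:counter}.

\begin{corol}\label{c:main}
Let $\eps>0$. Every closed manifold of dimension $n\geq4$ is a
connected summand of a closed $\eps$-Einstein manifold. Moreover, some
closed $\eps$-Einstein $4$-manifold admits no Einstein metric.
\end{corol}

Two features of these results cannot be avoided, as we check in Section
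\ref{s:counter}. First, the extra summands in Theorem \ref{t:four} are
needed, because the Hitchin--Thorpe inequality holds for
$\eps$-Einstein metrics with $\eps\leq1$. Second, Theorem \ref{t:local}
fails for $n=3$. On the other hand, we do not produce exact Einstein
metrics. Our $k_0$, $J$ and $\varrho$ depend on $\eps$, and for
$n\geq5$ we do not remove the hyperbolic summand used in Corollary
\ref{c:main}.

Lohkamp \cite{Lohkamp} showed that every manifold of dimension $n\geq3$
has a metric with Ricci curvature between two negative dimensional
constants, whose ratio is not made close to one. Almost hyperbolic
metrics were constructed by Gromov and Thurston \cite{GT}, Farrell and
Jones \cite{FJ} and Ontaneda \cite{Ontaneda}. These live on aspherical
manifolds, as do the Einstein metrics of Anderson \cite{AndDehn}, Bamler
\cite{Bamler} and Fine and Premoselli \cite{FP}. For recent
four-dimensional examples with pinched positive Ricci curvature see
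\cite{collapse}. The closest published relative of Theorem
\ref{t:local} seems to be \cite{FJ}, where $M$ is an exotic sphere.
Theorem \ref{t:four} has the same form as the theorem of Taubes
\cite{Taubes} on anti-self-dual metrics.

The proofs borrow several ideas. Changing the cross-section of a
hyperbolic end slowly comes from \cite{FJ}. We attach handles by
varying the parameter in the model metrics used in \cite{FP}; for
$1$-handles an exact construction is due to Mazzeo and Pacard
\cite{MP}. To pass to Theorem \ref{t:four} we need a \emph{simply
connected} $N$, and we get it by filling the cusps of a hyperbolic
manifold, in the spirit of \cite{Ivansic}. The filling of
\cite{AndDehn} kills only long loops. We kill short ones by inserting
small black holes along its core, combining the surgery of
\cite{AndHaus} with the periodic arrays of \cite{Myers,KN}.

\section{Proof of Theorem \ref{t:local}}

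\subsection{Changing an end}
Let $X$ be a compact $n$-manifold with boundary defining function
$\rho$. A metric $g$ on its interior is \emph{asymptotically
hyperbolic} if $\bar g=\rho^2g$ extends to a smooth metric on $X$ with
$|d\rho|_{\bar g}=1$ on $\partial X$. We fix $\eps>0$ and call $X$
\emph{good} if it has an asymptotically hyperbolic $\eps$-Einstein
metric. The ball is good.

\begin{lemma}\label{l:end}
If $X$ is good and $g'$ is any asymptotically hyperbolic metric defined
near $\partial X$, then $X$ has an $\eps$-Einstein metric equal to $g'$
near $\partial X$.
\end{lemma}

\begin{proof}
Let $g$ be asymptotically hyperbolic and $\eps$-Einstein. Take a cutoff
$\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and
for small $s>0$ set
$$\bar g_s^{-1}=(1-\chi_s)\,\bar g^{-1}+\chi_s\,(\bar g')^{-1},
\qquad \chi_s=\chi(-s\log\rho).$$
The metric $g_s=\rho^{-2}\bar g_s$ equals $g$ where $\rho\geq
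e^{-1/s}$. Elsewhere, in finitely many fixed charts of $X$,
$$\rho|\partial\bar g_s|+\rho^2|\partial^2\bar g_s|
+\big||d\rho|^2_{\bar g_s}-1\big|\leq C(s+\rho).$$
With the operators on the right taken with respect to $\bar g_s$, we
have
$$E(g_s)=\Ric+(n-2)\frac{\Hess\rho}{\rho}
+\Big(\frac{\Delta\rho}{\rho}+(n-1)\frac{1-|d\rho|^2}{\rho^2}\Big)
\bar g_s.$$
Hence $|E(g_s)|_{g_s}\leq C(s+e^{-1/s})$ where $\rho\leq e^{-1/s}$.
\end{proof}

\subsection{Handles of index at most $n-2$}
For $a\geq1$ put
$$V_a(r)=r^2-1-(a^2-1)(a/r)^{n-3}.$$
Let $r_a(\sigma)$ solve $r''=\frac12V_a'(r)$ with $r(0)=a$ and
$r'(0)=0$, so that $(r_a')^2=V_a(r_a)$, and let $f_a=r_a'/r_a''(0)$.
Then $r_a\geq a$ is even, $f_a$ is odd, and $f_a'(0)=1$. Note that
$r_1=\cosh$ and $f_1=\sinh$. We use polar coordinates $(\sigma,\theta)$
on $\RR^2$, and compactify $\RR^2$ to a disc $D^2$ with defining
function $e^{-\sigma}$.

\begin{lemma}\label{l:cigar}
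Let $(B,h)$ be a Riemannian $(n-2)$-manifold and let $a:B\to[1,A]$ be
smooth with $|da|_h\leq1$. Then
\begin{equation}\label{e:cigar}
g=d\sigma^2+f_a(\sigma)^2d\theta^2+r_a(\sigma)^2h
\end{equation}
is a smooth metric on $B\times\RR^2$, asymptotically hyperbolic along
$B\times\partial D^2$, and
\begin{equation}\label{e:cigarest}
|E(g)|\leq a^{-2}\,|\Ric_h+(n-3)h|_h
+C(n,A)\big(|da|_h+|\Hess a|_h\big).
\end{equation}
\end{lemma}

\begin{proof}
Smoothness at $\sigma=0$ follows from the parities above. For fixed $a$
and $u=1/r_a$ we have
$$d\sigma=-\frac{du}{u\sqrt{1-u^2-(a^2-1)a^{n-3}u^{n-1}}},$$
so $e^{-\sigma}/u$ is a smooth positive function of $(u,a)$ near $u=0$.
Therefore $e^{-\sigma}r_a$ and $e^{-\sigma}f_a$ are smooth positive
functions of $(e^{-\sigma},a)$ near $e^{-\sigma}=0$. This shows that
$g$ is asymptotically hyperbolic. It also shows that the derivatives of
$\log r_a$ and $\log f_a$ in $(\sigma,a)$, of any positive order, are
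bounded for $\sigma\geq1$ and $a\leq A$.

If $a$ is constant, the Ricci curvature in the directions of $\RR^2$ is
$$-\tfrac12V_a''-\tfrac{n-2}{2r}V_a'=-(n-1),$$
while on $B$ the Ricci tensor is $\Ric_h-(rV_a'+(n-3)V_a)h$. Thus
$E(g)=\Ric_h+(n-3)h$, which gives \eqref{e:cigarest}.

In general, fix $p\in B$ and let $g_0$ be \eqref{e:cigar} with $a$
frozen at $a(p)$. For $i=1,2$ the tensors
$\partial_a^i(f_a^2)\,d\theta^2+\partial_a^i(r_a^2)\,h$, evaluated at
$a(p)$, are bounded together with their covariant derivatives with
respect to $g_0$. For $\sigma\geq1$ this follows from the first
paragraph, and for $\sigma\leq1$ from smoothness on $\RR^2$. Moreover
$$\Hess_{g_0}a=\Hess_ha-\frac{r'}{r}(d\sigma\otimes da+da\otimes d\sigma).$$
So along $\{p\}\times\RR^2$ the tensor $g-g_0$ vanishes, and its first
two covariant derivatives are at most $C(|da|_h+|\Hess a|_h)$. The same
bound then holds for $\Ric_g-\Ric_{g_0}$.
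\end{proof}

The point of \eqref{e:cigarest} is that the geometry of $B$ becomes
irrelevant where $a$ is large.

\begin{propos}\label{p:handle}
If $X$ is good and $X'$ is obtained from $X$ by attaching a handle of
index $k$, with $1\leq k\leq n-2$, then $X'$ is good.
\end{propos}

\begin{proof}
Inside the attaching region $S^{k-1}\times D^{n-k}$, consider
$Z=S^{k-1}\times S^{n-k-2}$, where the second factor is a standard
sphere of codimension two. It has a product neighbourhood $Z\times D^2$
in $\partial X$. Choose a disc $D^{n-k-2}\subset S^{n-k-2}$, and let
$\Omega$ be $Z\times[0,1]$ with a $k$-handle attached along
$S^{k-1}\times D^{n-k-2}\times\{1\}$. This is a cobordism from $Z$ to a
closed manifold $Z'$. Since $D^{n-k-2}\times D^2$ is a standard ball in
$D^{n-k}$, we have
\begin{equation}\label{e:Xprime}
X'\cong X\cup_{Z\times D^2}(\Omega\times D^2).
\end{equation}
Fix a metric $h_\Omega$ on $\Omega$ which is a product near the
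boundary, where it induces metrics $\gamma$ on $Z$ and $\gamma'$ on
$Z'$.

By Lemma \ref{l:end} we may assume that
$g=\rho^{-2}(d\rho^2+dy^2+\gamma)$ near $Z$, with $y\in D^2$.
Substituting
\begin{equation}\label{e:polar}
\rho=\frac{e^{-t}}{\cosh\sigma},\qquad y=e^{-t}\tanh\sigma\,e^{i\theta},
\end{equation}
we find that for $t$ larger than some $t_0$,
$$g=d\sigma^2+\sinh^2\!\sigma\,d\theta^2
+\cosh^2\!\sigma\,(dt^2+e^{2t}\gamma).$$
This is \eqref{e:cigar} with $a=1$. For large $T$ we replace this
region by $B\times\RR^2$, where
$$B=\big(Z\times(t_0,T]\big)\cup\Omega\cup\big(Z'\times[T,\infty)\big).$$
Fix a smooth function $\psi$ which vanishes near $0$ and satisfies
$\psi(s)=s$ for $|s|\geq1$. On the three pieces of $B$ let $h$ be
$$dt^2+e^{2T+2\psi(t-T)}\gamma,\qquad e^{2T}h_\Omega,\qquad
dt^2+e^{2T+2\psi(t-T)}\gamma'.$$
Let $B_0=\Omega\cup\{|t-T|\leq1\}$. For large $T$, the quantity
$|\Ric_h+(n-3)h|$ is at most a dimensional constant $c$ on $B_0$, and
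it is $O(e^{-2t})$ elsewhere.

Choose $A\geq1$ with $cA^{-2}<\eps/2$. Let $a=A$ on $B_0$, and let $a$
decrease to $1$ as a function of $|t-T|$ over an interval so long that
the last term of \eqref{e:cigarest} is below $\eps/2$. The length
needed does not depend on $T$. Finally take $T$ large. The metric
\eqref{e:cigar} then agrees with $g$ near $t=t_0$ and is
$\eps$-Einstein.

We compactify $B\times\RR^2$ to $B\times D^2$. On the far end of $B$,
where $a=1$ again, we use \eqref{e:polar} to add a copy of $Z'$ at
$t=\infty$. The result is the manifold \eqref{e:Xprime}, and the metric
is asymptotically hyperbolic.
\end{proof}

\subsection{Handles of index $n-1$}

\begin{propos}\label{p:top}
If $X$ is good and $X'$ is obtained from $X$ by attaching an
$(n-1)$-handle, then the interior connected sum $X'\#J$ is good for
some closed simply connected $J$. For $n=4$, $J$ can be taken to be a
connected sum of copies of $S^2\times S^2$.
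\end{propos}

\begin{proof}
Let $y$ be the normal coordinate to the attaching sphere $S^{n-2}$ in
$\partial X$, and let $\gamma$ be the unit round metric. By Lemma
\ref{l:end} we may assume that
$g=\rho^{-2}(d\rho^2+dy^2+\frac14\gamma)$ near this sphere. We use
\eqref{e:polar} without the angle and with $\sigma\in\RR$. For
$t>t_0$ we get
\begin{equation}\label{e:fuchs}
g=d\sigma^2+\cosh^2\!\sigma\;h,
\end{equation}
with $h=dt^2+\frac14e^{2t}\gamma$. For any $h$, the metric
\eqref{e:fuchs} has $E(g)=\Ric_h+(n-2)h$. So for large $T$ we can
change $h$ on $[T,T+1]$ into the hyperbolic metric
$dt^2+\sinh^2\!t\,\gamma$, keeping $g$ $\eps$-Einstein.

Let $Y$ be a closed hyperbolic $(n-1)$-manifold containing a ball of
radius $T+2$, and let $Y_0$ be the complement of the concentric open
ball of radius $T+1$. We continue $h$ beyond $t=T+1$ by the metric of
$Y_0$. This shows that
$$X_1=X\cup_{S^{n-2}\times D^1}(Y_0\times D^1)$$
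is good.

Every closed hyperbolic manifold has a stably parallelisable finite
cover \cite{Sullivan}, so we may assume that $Y$ bounds a compact
connected oriented manifold $W$. We may also assume that $W$ has one
$0$-handle and that its other handles have index between $2$ and $n-1$.
For $n\geq5$, make $W$ simply connected by surgery and trade away its
$1$-handles \cite{WallGC}. For $n=4$, take $W$ to be a ball with
$2$-handles of even framing; its double is then a connected sum of
copies of $S^2\times S^2$ \cite{GS}. In both cases let $J$ be the
double of $W$, which is simply connected.

Turned upside down, $W$ minus its $0$-handle is built on $Y$ from
handles of index between $1$ and $n-2$. These miss a tube around a
gradient line from $Y$ to the $0$-handle, and after an isotopy the tube
starts at the ball $Y\setminus Y_0$. Attach these handles to $X_1$
along both $Y_0\times\{1\}$ and $Y_0\times\{-1\}$. The result is good
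by Proposition \ref{p:handle}. What has been added to $X$ is the
complement in $J$ of two $0$-handles joined by a tube. This is $J$
minus a ball, glued to $X$ along an equatorial band $S^{n-2}\times D^1$
of its boundary. So the result is $X'\#J$.
\end{proof}

\subsection{Conclusion}
Take a handle decomposition of $M$ with one $0$-handle and one
$n$-handle. Interior connected sums do not affect later attachments, so
Propositions \ref{p:handle} and \ref{p:top} show that $M\#J$ minus an
open ball is good, with $J$ as in Theorem \ref{t:local}. By Lemma
\ref{l:end} we may assume that its metric is
$dt^2+\sinh^2\!t\,g_{S^{n-1}}$ for $t\geq\varrho-1$, in a standard
collar of the boundary sphere. The part $\{t<\varrho\}$, together with
everything it encloses, can now be substituted for the hyperbolic ball
in $N$. \qed

\section{Proof of Theorem \ref{t:four}}

By Theorem \ref{t:local} it suffices to prove the following.

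\begin{propos}\label{p:sc}
Given $\eps,\varrho>0$, for all large $k$ the manifold
$\#\,k\,(S^2\times S^2)$ has an $\eps$-Einstein metric containing a
hyperbolic ball of radius $\varrho$.
\end{propos}

\subsection{A hyperbolic manifold generated by its cusps}
A spin structure on a flat torus $T^3$ differs from the translation
invariant one by a class $s\in H^1(T^3;\ZZ_2)$. When the circles in a
primitive class $e$ are filled in by discs, the spin structure extends
if and only if $s(e)=1$.

\begin{lemma}\label{l:hyp}
There is an oriented hyperbolic $4$-manifold $N$ of finite volume, with
torus cusps, and a basis $e_1,e_2,e_3$ of the fundamental group of each
cusp, such that:
\begin{enumerate}
\item[(i)] $N$ contains a ball of radius $\varrho$ and has an
orientation reversing isometry;
\item[(ii)] the classes $e_1,e_2$ of all the cusps normally generate
$\pi_1(N)$;
\item[(iii)] $N$ has a spin structure with $s(e_1)=s(e_2)=1$ on every
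cusp.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from the regular ideal $24$-cell in $\HH^4$, which is
right-angled and has cubical vertex links, and from its standard
colouring (see \cite{KM}). Its facets are indexed by the binary
tetrahedral group $2T$ of unit quaternions, and its vertices by the
remaining $24$ elements of the binary octahedral group. Facets $p,p'$
are adjacent if $\langle p,p'\rangle=\frac12$. If
$\langle p,p'\rangle=0$, they are opposite faces of the link of the
vertex $(p+p')/\sqrt2$. Colour the facets by the three cosets of
$Q_8=\{\pm1,\pm i,\pm j,\pm k\}$. Adjacent facets then have different
colours, and each link has one opposite pair of each colour.

The vertices also form three cosets of $Q_8$. We \emph{mark} them with
colours by any bijection between these cosets and the colours. For a
colour $c$ let $G_c$ be the graph whose nodes are the facets of colour
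$c$, two of them being joined when they are opposite at a vertex not
marked $c$. Each $G_c$ is the complete bipartite graph $K_{4,4}$. For
instance, if $c=Q_8$ and the coset of $(1+i)/\sqrt2$ is marked $c$, the
two parts are $\{\pm1,\pm i\}$ and $\{\pm j,\pm k\}$. The other cases
follow by permuting $i,j,k$ cyclically and multiplying by elements of
$2T$. In particular each $G_c$ is $2$-connected.

Suppose that we double such a coloured and marked polytope along a
facet $F$. The double is again ideal and right-angled, and inherits
colours and marks. We claim that its three graphs are still
$2$-connected. If $F$ does not have colour $c$, the new graph is the
union of two copies of $G_c$ which share the facets adjacent to $F$,
and there are at least two of these. If $F$ has colour $c$, the new
graph consists of two copies of $G_c-F$, with each neighbour of $F$
joined to its mirror image. Delete a node $F'$ from one copy. Since
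$G_c-F'$ is connected, each component of $G_c-F-F'$ contains a
neighbour of $F$, and so is joined to the other copy, which is
connected. This proves the claim.

Fix an interior point. Only finitely many walls of the tessellation by
$24$-cells pass within distance $\varrho$ of it, and a wall along which
we have doubled never supports a facet again. So finitely many
doublings give a polytope $P$ containing a ball of radius $\varrho$.

Let $\mathcal W$ be the reflection group of $P$, let $\Gamma$ be the
kernel of the colouring homomorphism $\mathcal W\to\ZZ_2^3$, and set
$N=\HH^4/\Gamma$. The group $\Gamma$ acts freely and preserves
orientation, and (i) holds. The stabiliser $\mathcal W_v$ of a vertex
$v$ maps onto $\ZZ_2^3$. Hence $v$ gives a single cusp, whose group
$\ZZ^3$ is generated by the three products of opposite reflections. Let
$e_3$ be the product whose colour is the mark of $v$, and let $e_1,e_2$
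be the other two.

Let $\Gamma'$ be the normal closure in $\Gamma$ of all the $e_1,e_2$.
Since $\mathcal W=\Gamma\mathcal W_v$ and $\langle e_1,e_2\rangle$ is
normal in $\mathcal W_v$, the group $\Gamma'$ is normal in
$\mathcal W$. As each $G_c$ is connected, all reflections in facets of
one colour coincide in $\mathcal W/\Gamma'$. This quotient is therefore
generated by three commuting involutions, so $\Gamma'=\Gamma$. This is
(ii).

For (iii), cut off the vertices of $P$ by horospheres. Choose smooth
functions $\varphi_c\geq0$ vanishing exactly, and to first order, on
the facets of colour $c$, with $\varphi_c=1-x_c^2$ on each link
$[-1,1]^3$. The truncated manifold $N$ is the regular level set
$$\{(x,y)\in P\times\RR^3:\ y_c^2=\varphi_c(x)\text{ for }c=1,2,3\}.$$
Since $P$ is contractible, this gives a stable framing of $N$. On each
cusp torus it is the product of the framings of three unit circles in
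the plane, each of which bounds a disc.
\end{proof}

\subsection{The topology of the filling}
Fix a cusp and integers $j,L\geq1$. Let $(\psi,\phi,z)$ be circle
coordinates on $T^3$ whose coordinate circles represent $e_1$,
$e_2+Le_1$ and $e_3$. Fill in the $\phi$-circles by discs, to get
$S^1_\psi\times D^2\times S^1_z$. Take $j$ disjoint round balls in
$D^2\times S^1_z$ centred on the core circle, and replace each
$S^1_\psi\times D^3$ by $D^2\times S^2$, using the product framing. We
call the result the \emph{$(j,L)$-filling} of the cusp.

\begin{lemma}\label{l:top}
There are integers $j_0$ and $k_1$, depending only on $N$, with the
following property. Give one fixed cusp of $N$ the $(j,L)$-filling and
all the others the $(1,L)$-filling, where $j\geq j_0$ and $L$ is even.
Then the result is diffeomorphic to $\#\,(k_1+j)(S^2\times S^2)$.
\end{lemma}

\begin{proof}
Call the result $N_{j,L}$. Each filling kills $e_1$ and $e_2+Le_1$ and
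adds no generators, so $N_{j,L}$ is simply connected by Lemma
\ref{l:hyp}(ii). Each filling is the union of a product end and some
surfaces whose meridians are $e_1$ or $e_2+Le_1$. Since $L$ is even,
$N_{j,L}$ is spin by (iii).

The $(1,L)$-filling is a twin in the sense of Montesinos
\cite{Montesinos}, and we recall why it does not depend on the even
number $L$. Completing the solid torus $D^2\times S^1_z$ to $S^3$
identifies the filling with the complement of a neighbourhood of the
torus $|w_1|=|w_2|=1/\sqrt2$ in $S^4\subset\mathbb C^2\times\RR$, where
$\psi=\arg w_1$ and $\phi=\arg w_2$. The boundary map
$(\psi,\phi,z)\mapsto(\psi,\phi+2\psi,z)$ extends over
$S^1_\psi\times D^2\times S^1_z$. It extends over $D^2\times S^2$ too,
because $\pi_1(SO(3))=\ZZ_2$. Conjugating by the exchange of $w_1$ and
$w_2$, we see that $(\psi,\phi,z)\mapsto(\psi+2\phi,\phi,z)$ also
extends over the filling. This map changes $L$ into $L+2$. So $N_{1,L}$
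is a single manifold $N_1$.

By Novikov additivity $N_1$ has signature zero, since $N$ has an
orientation reversing isometry and the fillings embed in $S^4$. Its
intersection form is even, and so is a sum of hyperbolic planes. Wall's
theorem \cite{Wall} says that closed simply connected $4$-manifolds
with isomorphic forms become diffeomorphic after adding enough copies
of $S^2\times S^2$. Finally, $N_{j,L}$ is spin and comes from $N_1$ by
$j-1$ surgeries on contractible circles, so it is
$N_1\#(j-1)(S^2\times S^2)$.
\end{proof}

Proposition \ref{p:sc} now follows by applying the next statement in
cusp neighbourhoods that miss the ball of radius $\varrho$.

\begin{propos}\label{p:fill}
Consider a hyperbolic cusp $(-\infty,0]\times T^3$, a basis
$e_1,e_2,e_3$ of $\pi_1(T^3)$, an integer $j\geq1$ and $\eps>0$. For
all large $L$, the $(j,L)$-filling has an $\eps$-Einstein metric which
agrees with the cusp metric near $\{0\}\times T^3$.
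\end{propos}

\subsection{The black hole}
We first prepare the model for $D^2\times S^2$. On $\RR\times\RR^3$ we
use coordinates $(t,x)$ and the flat metric $\delta=dt^2+dx^2$. We
write $(\sigma,\theta,z)$ for the cylindrical coordinates of $x$, and
$\vartheta$ for its angle with the $z$-axis. All tensors will be
invariant under $\partial_t$ and $\partial_\theta$. Bounds such as
$O(|x|^p)$ on a metric or a perturbation include the corresponding
bounds on two derivatives. We denote by $\Ric'_g$ the linearisation of
$\Ric$ at $g$. With $D=dx^2-dt^2$, we have
\begin{equation}\label{e:newton}
\Ric'_\delta(uD)=0\qquad\text{for every harmonic function }u(x).
\end{equation}

The Riemannian Kerr metric \cite{GH} is the Ricci-flat metric
\begin{align*}
\Sigma\Big(\frac{dr^2}{\Delta}+d\vartheta^2\Big)
&+\frac{\Delta}{\Sigma}\big(dt+a\sin^2\!\vartheta\,d\theta\big)^2\\
&+\frac{\sin^2\!\vartheta}{\Sigma}\big((r^2-a^2)d\theta-a\,dt\big)^2,
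\end{align*}
where $\Delta=r^2-2mr-a^2$, $\Sigma=r^2-a^2\cos^2\vartheta$ and $r\geq
r_+=m+\sqrt{m^2+a^2}$. For small $b$, determine $(m,a)=(m_b,a_b)$ near
$(1,0)$ by
$$\frac{\sqrt{m^2+a^2}}{2mr_+}=\frac14,\qquad \frac{a}{2mr_+}=b.$$
After the identification $(t,\theta)\sim(t+8\pi,\theta+8\pi b)$ we get
a smooth metric $g_b$ on $\RR^2\times S^2$, with angle $t/4$ on $\RR^2$
and longitude $\theta-bt$ on $S^2$. In these angles, and with radius
$\sqrt{r-r_+}$ on $\RR^2$, it depends smoothly on $b$. The metric $g_0$
is Schwarzschild. For large $r$ we instead use the coordinates $(t,x)$
with $|x|=r-m_b$. For $|x|\geq5$ they give
\begin{equation}\label{e:kerr}
g_b=\delta+\frac{2m_b}{|x|}D+O(|x|^{-2}),\qquad
g_b-g_0=O(|b|\,|x|^{-1}).
\end{equation}

The black hole will sit in a background whose quadratic part is built
from
$$Q_1=\tfrac32\sigma^2(dt^2+dz^2),\qquad Q_2=(2z^2-\sigma^2)D.$$
We need to continue these tensors through it. From now on $\chi$ is a
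cutoff equal to $0$ on $[0,5]$ and to $1$ on $[10,\infty)$.

\begin{lemma}\label{l:corr}
For $q\geq1$ and small $b$ there is a smooth symmetric tensor $k$ on
$\RR^2\times S^2$ with $k=O(q|x|^2)$,
$$k=Q_1+qQ_2+O(q|x|)\quad\text{for }|x|\geq10,$$
and $|\Ric'_{g_b}(k)+3g_b|\leq Cq|b|$. All constants are universal.
\end{lemma}

\begin{proof}
First let $b=0$, and put $F=1-2/r$. The static quadrupole perturbation
of the Schwarzschild metric \cite{RW,BP} is
$$k_2=(3\cos^2\!\vartheta-1)\Big[r(r-2)\Big(\frac{dr^2}{F}-F\,dt^2\Big)
+(r^2-2)\,r^2g_{S^2}\Big].$$
It is smooth at $r=2$ and satisfies $\Ric'_{g_0}(k_2)=0$ and
$k_2=Q_2+O(|x|)$.

Next, the metrics $V\,dt^2+dr^2/V+r^2g_{S^2}$ with
$V=1-2m/r+\lambda r^2$ have Einstein constant $-3\lambda$. Choose
$m=m(\lambda)$ so that $V'=\frac12$ at the zero of $V$ near $r=2$, and
translate $r$ so that this zero stays at $2$. We obtain a smooth family
on $\RR^2\times S^2$. Its derivative $k_0$ at $\lambda=0$ satisfies
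$\Ric'_{g_0}(k_0)=-3g_0$ and $k_0=Q_0+O(|x|)$, where
$Q_0=|x|^2dt^2-(x\cdot dx)^2$. A direct computation gives
$$Q_1=Q_0+\tfrac12Q_2+\mathcal L_Y\delta,\qquad
Y=\big(\tfrac14\sigma^3-\tfrac12\sigma z^2\big)\partial_\sigma
+\sigma^2z\,\partial_z.$$
So $k_0+(q+\frac12)k_2+\mathcal L_{\chi(|x|)Y}\,g_0$ has the required
properties for $b=0$.

For $b\neq0$, transplant this tensor in two ways: by the smooth
coordinates of $\RR^2\times S^2$, and by the coordinates $(t,x)$. Let
$k$ be $1-\chi(|x|)$ times the first plus $\chi(|x|)$ times the second.
The bound on $\Ric'_{g_b}(k)+3g_b$ follows from smooth dependence on
$b$ where $|x|\leq10$, and from \eqref{e:kerr} where $|x|\geq10$.
\end{proof}

\subsection{Proof of Proposition \ref{p:fill}}
We fix a large number $\Lambda$, depending only on $\eps$, and then let
$L\to\infty$. Implied constants are universal, and $o(1)$ refers to
this limit.

\emph{Step 1: the shape of the cusp.} If $\gamma_\tau$ is a family of
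translation invariant metrics on $T^3$ varying slowly enough, then
$d\tau^2+e^{2\tau}\gamma_\tau$ is $\eps$-Einstein. So we may assume
that, deep in the cusp, the metric is $d\tau^2+e^{2\tau}\gamma$, where
$e_1,e_2,e_3$ are orthogonal for $\gamma$ with lengths $1$, $1$ and
$j\Lambda$.

\emph{Step 2: filling the long circle.} As in \cite{AndDehn}, consider
the Einstein metric on $\RR\times\RR^3$ given by
$$\hat g=d\sigma^2+\tfrac49\,w'(\sigma)^2d\theta^2
+w(\sigma)^2(dt^2+dz^2),\qquad w=\cosh^{2/3}\big(\tfrac32\sigma\big).$$
It has $E(\hat g)=0$, and near the axis
\begin{equation}\label{e:axis}
\hat g=\delta+Q_1+O(\sigma^4).
\end{equation}
Set
$$\ell=\frac{4\pi}{3(1+L^2)},\qquad \omega=\frac{3L}{2},\qquad
d=\Lambda\ell\sqrt{1+L^2},$$
and divide by the isometries
$$e_1:(t,\theta)\mapsto(t+\ell,\theta+\omega\ell),\qquad
e_3:z\mapsto z+jd.$$
Define $e_2$ by requiring the $\theta$-circle to be $e_2+Le_1$. In the
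coordinates $(\frac23\theta,t)$ we have $e_1=\ell(L,1)$ and
$e_2=\ell(1,-L)$. So, up to an error $O(e^{-3\sigma})$, the quotient is
isometric to the cusp of Step 1, and a fixed slab in $\tau$ corresponds
to values of $\sigma$ within bounded distance of $\log L$.
Interpolating on such a slab costs $o(1)$. This fills in the
$\phi$-circles, where $\psi=2\pi t/\ell$ and $\phi=\theta-\omega t$.

\emph{Step 3: the scales.} We will put a black hole at each point
$x_i=(0,0,id)$, $i\in\ZZ$, which performs the $j$ surgeries in the
quotient. Set
$$\mu=\frac{\ell}{8\pi},\qquad b=\omega\mu,\qquad m=\mu m_b,\qquad
q=\frac{2\zeta(3)m}{d^3}.$$
Up to universal factors,
\begin{equation}\label{e:scales}
m\sim\mu\sim L^{-2},\qquad b\sim L^{-1},\qquad d\sim\Lambda L^{-1},
\qquad q\sim L\Lambda^{-3}.
\end{equation}
Let $G=\mu^2g_b$ and $K=\mu^4k$, with $k$ from Lemma \ref{l:corr}, and
multiply the coordinates $(t,x)$ of the model by $\mu$. The
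identification defining $G$ is then exactly $e_1$, and its smooth
angles are $\psi$ and $\phi$, so the framing is the required one. We
have $K=O(q|x|^2)$ and $|\Ric'_G(K)+3G|\leq Cqb$. For $|x|\geq10\mu$,
\begin{equation}\label{e:GK}
G=\delta+\frac{2m}{|x|}D+O\Big(\frac{\mu^2}{|x|^2}\Big),\qquad
K=Q_1+qQ_2+O(q\mu|x|).
\end{equation}

\emph{Step 4: away from the black holes.} The function
$$U(x)=\frac{m}{|x|}+u(x),\qquad
u(x)=m\sum_{i\neq0}\Big(\frac1{|x-x_i|}-\frac1{|x_i|}\Big),$$
is harmonic away from the $x_i$ and has period $d$ in $z$. Its average
over $z$ is $-\frac{2m}{d}\log(\sigma/d)$ plus a constant multiple of
$m/d$, and its other Fourier modes decay exponentially in $\sigma/d$.
So at distance at least $d/4$ from the $x_i$,
$$|U|\leq C\frac md\log\Big(2+\frac\sigma d\Big),\qquad
|\partial^iU|\leq C\frac md\,(d+\sigma)^{-i}\quad(i=1,2).$$
In this region we put
$$g_{\rm out}=\hat g+h,\qquad h=2\big(1-\chi(10\sigma)\big)UD.$$
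The tensor $h$ is supported in $\{\sigma\leq1\}$. By \eqref{e:newton}
and \eqref{e:axis},
\begin{align*}
|E(g_{\rm out})|
&\leq C\sum_{i=0}^2\sigma^i|\partial^ih|
+C\big(|h||\partial^2h|+|\partial h|^2\big)\\
&\leq C\frac md\log\frac1d+C\frac{m^2}{d^4}
\;\leq\; o(1)+C\Lambda^{-4}.
\end{align*}

\emph{Step 5: near a black hole.} For $|x|\leq d/2$, expansion in
spherical harmonics gives $2u=q(2z^2-\sigma^2)+O(q|x|^4/d^2)$. By
\eqref{e:newton} and \eqref{e:axis}, the remainder
$$p=\hat g-\delta+2uD-Q_1-qQ_2$$
satisfies $p=O(q|x|^4/d^2)$ and $|\Ric'_\delta(p)|\leq C|x|^2$. On the
part $\{|x|\leq d/2\}$ of the rescaled model we put
$$g_{\rm in}=G+K+\chi(|x|/\mu)\,p.$$
Since $G-\delta=O(\mu/|x|)$ for $|x|\geq5\mu$, and the cutoff varies
only where $|x|\sim\mu$,
$$\big|\Ric'_G\big(\chi(|x|/\mu)\,p\big)\big|
\leq C|x|^2+C\frac{q\mu|x|}{d^2}\leq Cd^2+C\frac{q\mu}{d}.$$
Moreover $g_{\rm in}-G=O(q|x|^2)$ and $qd^2=o(1)$. So $g_{\rm in}$ is a
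metric, and the terms of $\Ric(g_{\rm in})$ that are nonlinear in
$g_{\rm in}-G$ are at most $Cq^2d^2$. As $G$ is Ricci-flat,
\eqref{e:scales} gives
$$|E(g_{\rm in})|\leq C\Big(qb+qd^2+\frac{q\mu}{d}+q^2d^2\Big)
\leq C\Lambda^{-3}+o(1).$$

\emph{Step 6: matching.} On $d/4\leq|x|\leq d/2$, \eqref{e:GK} gives
\begin{align*}
g_{\rm in}-g_{\rm out}
&=\Big(G-\delta-\frac{2m}{|x|}D\Big)+(K-Q_1-qQ_2)\\
&=O\Big(\frac{\mu^2}{d^2}+q\mu d\Big).
\end{align*}
Interpolating with a cutoff at scale $d$ therefore changes $E$ by at
most $C(\mu^2d^{-4}+q\mu d^{-1})\leq C\Lambda^{-4}$. We do the same
around every $x_i$. The resulting metric descends to the
$(j,L)$-filling, and wherever it has been changed after Step 1 it
satisfies $|E|\leq C\Lambda^{-3}+o(1)$. It suffices to choose $\Lambda$
with $C\Lambda^{-3}<\eps/2$. This proves Proposition \ref{p:fill}, and
with it Theorem \ref{t:four}. \qed

\section{Counterexamples to stronger statements}\label{s:counter}

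\begin{propos}
Let $\eps\leq1$. Every closed oriented $\eps$-Einstein $4$-manifold
satisfies $2\chi>3|\tau|$, where $\chi$ is the Euler characteristic and
$\tau$ the signature. No closed $\eps$-Einstein $3$-manifold has
$S^1\times S^2$ as a connected summand.
\end{propos}

\begin{proof}
In dimension four, the Gauss--Bonnet and signature formulas
\cite{Besse} give
\begin{equation}\label{e:HT}
2\chi\pm3\tau=\frac1{4\pi^2}\int\Big(2|W^\pm|^2+\frac{R^2}{24}
-\frac{|\Rico|^2}{2}\Big).
\end{equation}
The integrand is positive because $|R|>10$ and $|\Rico|<1$. In
dimension three, the sectional curvatures of an $\eps$-Einstein metric
are at most $-1+\frac{\sqrt3}{2}\eps<0$, so the manifold is aspherical.
\end{proof}

In particular, the number $k_0$ in Theorem \ref{t:four} cannot be
bounded independently of $M$.

\begin{proof}[Proof of the second part of Corollary \ref{c:main}]
The manifold $\CP^2$ has a handle decomposition without $3$-handles. By
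Theorem \ref{t:local}, $X=\CP^2\#N$ is $\eps$-Einstein for a suitable
closed oriented hyperbolic $N$. That $X$ has no Einstein metric is an
instance of an argument of Sambusetti \cite{Sambusetti}. Since
$\pi_1(X)$ has exponential growth, such a metric could be scaled to
have $\Ric=-3g$, and its volume entropy would be at most $3$. As $X$
maps to $N$ with degree one, the entropy inequality of Besson, Courtois
and Gallot \cite{BCG} would give $\vol(X)\geq\vol(N)$. Then
\eqref{e:HT} would imply $2\chi(X)-3\tau(X)\geq2\chi(N)$, whereas the
left-hand side equals $2\chi(N)-1$.
\end{proof}

\end{document}
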